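\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\E}{\mathbb E}
\newcommand{\Ex}{\mathrm E}
\newcommand{\Prob}{\operatorname{Prob}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\CC}{\mathcal C}
\newcommand{\EE}{\mathcal E}
\newcommand{\OO}{\mathcal O}
\newcommand{\TT}{\mathcal T}
\newcommand{\NN}{\mathcal N}
\newcommand{\med}{\mathfrak m}
\newcommand{\hk}{\mathsf p}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Two cities in the parabolic Anderson model]{Two cities in the parabolic Anderson model\\ with a general i.i.d.\ potential}
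\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $u$ solve $\partial_tu=\Delta u+\xi u$ on $\Z^d$ from a unit mass at the origin, where $\xi$ is a non-constant i.i.d.\ potential whose positive part has a moment of order larger than $d$. Apart from a weak condition that lets the mass escape to infinity, nothing else is assumed; in particular, atoms and hard traps are allowed. We prove that almost surely, at all large times, the normalized solution is close to a mixture of two principal eigenfunctions living in boxes of polylogarithmic radius. Two boxes are necessary, while one suffices with probability tending to one. For doubly-exponential tails the two islands have bounded size, as predicted by Biskup, K\"onig and dos Santos. For heavier tails they are single sites, and for bounded potentials with regular Lifshitz tails we find their exact order of size. The proof needs no eigenvalue order statistics. It rests on the fact that the level sets of the cost of reaching an island are porous.
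\end{abstract}

\maketitle

\section{Introduction}

The parabolic Anderson model (PAM) is the heat equation on $\Z^d$ with a random potential,
\begin{equation}\label{PAM}
\partial_tu(x,t)=\Delta u(x,t)+\xi(x)u(x,t),\qquad u(\cdot,0)=\mathbf 1_0 .
\end{equation}
Here $\Delta f(x)=\sum_{y\sim x}[f(y)-f(x)]$, and the $\xi(x)$ are i.i.d.\ with values in $[-\infty,\infty)$. If $X$ is the random walk with generator $\Delta$, then the solution and its total mass are given by
\begin{equation}\label{FK}
u(x,t)=\E_0\Bigl[e^{\int_0^t\xi(X_s)\,ds};\,X_t=x\Bigr],\qquad U(t)=\sum_xu(x,t).
\end{equation}
See \cite{GM90} for the foundations and \cite{K16} for a survey.

At large times most of the mass lies on a few small islands on which $\Delta+\xi$ has a large local eigenvalue. How many islands are needed? The mass evolves continuously and has to move infinitely often to a better and more distant island, so one island cannot serve for all times. K\"onig, Lacoin, M\"orters and Sidorova \cite{KLMS09} showed that, for Pareto potentials, two lattice sites almost surely suffice at all large times. This is their \emph{two cities theorem}.

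For potentials with doubly-exponential tails, such as
\begin{equation}\label{dexp}
\Prob(\xi(0)>v)=\exp\{-e^{v/\rho}\},
\end{equation}
Biskup, K\"onig and dos Santos \cite[Theorem 2.3]{BKS18} proved that, \emph{in probability}, all but a small fraction of the mass lies in one bounded island. They assumed a smooth upper tail and an integrability condition on the lower tail. They expected that an almost sure two cities theorem holds, and that for $d\ge2$ the lower tail condition can be reduced to $\xi(0)>-\infty$.

We prove the two cities theorem for these potentials, with no condition on a finite lower tail when $d\ge2$. In fact we show that the number of cities does not depend on the law of the potential. The law only determines their size.

\section{Main results}

We write $|x|$ for the supremum norm, $B_n(x)=\{y\in\Z^d:|y-x|\le n\}$ and $B_n=B_n(0)$. Paths are nearest-neighbor paths. The symbols $\Prob$ and $\Ex$ refer to the potential. For finite $D\subset\Z^d$, let $\lambda_1(D)\ge\lambda_2(D)\ge\dots$ be the eigenvalues of $\Delta+\xi$ on $D\cap\{\xi>-\infty\}$ with zero boundary conditions. Eigenvalues that do not exist are set to $-\infty$.

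\subsection{Assumptions}
The following two assumptions are in force throughout.

\begin{assumption}[Upper tails]\label{A1}
The variable $\xi(0)$ is not a.s.\ constant, and $\Ex[(\xi(0)^+)^q]<\infty$ for some $q>d$.
\end{assumption}

\begin{assumption}[Lower tails]\label{A2}
If $d\ge2$, then $\Prob(\xi(0)>-\infty)$ exceeds the critical value of site percolation on $\Z^d$. If $d=1$, then $\Ex[(\ln(1+\xi(0)^-))^\delta]<\infty$ for some $\delta>0$.
\end{assumption}

The moment condition is close to the threshold for existence of the solution, which already fails for Pareto tails of index $d$ \cite{GM90}. Let $\OO$ be the event that the origin lies in an infinite cluster of $\{\xi>-\infty\}$. It has positive probability, and probability one if $\xi(0)$ is real-valued. Off $\OO$ the solution is confined to a fixed finite set. Both assumptions are implied by those of \cite{BKS18}.

\subsection{Results: Mass concentration}
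Put $\varrho_t=(\ln t)^7$. When $\lambda_1(B_{\varrho_t}(z))$ is simple, let $\varphi_{t,z}$ be its non-negative eigenfunction, extended by zero and normalized to have sum one. This eigenvalue is simple for the boxes that appear below.

\begin{theorem}[Two cities]\label{T1}
There are processes $Z^1_t,Z^2_t\in\Z^d$ and $\pi_t\in[\frac12,1]$, depending only on $\xi$, such that the following hold almost surely on $\OO$.
\begin{enumerate}
\item[(i)] For all sufficiently large $t$,
\[
\Bigl\|\frac{u(\cdot,t)}{U(t)}-\pi_t\,\varphi_{t,Z^1_t}-(1-\pi_t)\,\varphi_{t,Z^2_t}\Bigr\|_{1}\le e^{-(\ln t)^2/2}.
\]
\item[(ii)] We have $\liminf_{t\to\infty}\pi_t=\frac12$, and $|Z^1_t-Z^2_t|>\frac12(\ln t)^8$ for all large $t$ with $\pi_t<1$.
\item[(iii)] The set of times $\{t:\pi_t<1\}$ has density zero.
\end{enumerate}
Moreover, $\Prob(\pi_t=1\mid\OO)\to1$ as $t\to\infty$.
\end{theorem}

By (ii) there are arbitrarily large times at which the mass is split almost evenly between two distant boxes. So the number two is optimal for every potential that we consider.

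\subsection{Results: Size of the cities}
We describe three cases. In the first two, $\xi(0)$ is unbounded above and, for some $\sigma<2$, we consider the condition
\begin{equation}\label{tail}
\Prob(\xi(0)>v+\chi)\ge\Prob(\xi(0)>v)^\sigma\qquad\text{for all large }v.
\end{equation}
In the third, $\operatorname{esssup}\xi(0)=0$, and we use the integrated density of states
\[
\NN(E)=\lim_{n\to\infty}|B_n|^{-1}\#\{k:\lambda_k(B_n)\ge-E\}.
\]

\begin{theorem}[Size of the cities]\label{T2}
There are processes $Y^1_t,Y^2_t\in\Z^d$, equal whenever $\pi_t=1$, and constants $c,C>0$ such that the quantity
\[
\mathcal M_t(R)=\frac1{U(t)}\sum_{x\notin B_R(Y^1_t)\cup B_R(Y^2_t)}u(x,t)
\]
behaves as follows, almost surely on $\OO$.
\begin{enumerate}
\item[(a)] If \eqref{tail} holds for some $\chi>0$, then $\limsup_{t\to\infty}\mathcal M_t(R)\le Ce^{-cR}$ for all $R\ge0$.
\item[(b)] If \eqref{tail} holds for every $\chi>0$, then $\mathcal M_t(0)\to0$.
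\item[(c)] Suppose that $\operatorname{esssup}\xi(0)=0$ and that $-\ln\NN(E)$ varies regularly with index $-\nu<0$ as $E\downarrow0$. Let $\alpha_t\to\infty$ satisfy $-\ln\NN(\alpha_t^{-2})\sim d\ln t$. Then, for all $R\ge0$,
\[
\limsup_{t\to\infty}\mathcal M_t(R\alpha_t)\le Ce^{-cR}\qquad\text{and}\qquad\limsup_{t\to\infty}\,\alpha_t^d\max_x\frac{u(x,t)}{U(t)}\le C .
\]
\end{enumerate}
\end{theorem}

Case (a) covers \eqref{dexp}, and all potentials of \cite{BKS18}, by taking $\chi<\rho\ln2$. Case (b) covers Weibull, Gaussian, geometric and Poisson potentials, as well as Pareto potentials of index larger than $d$. The hypothesis of (c) holds, by \cite[Theorem 1.3]{BK01}, for the class of bounded potentials studied there. This class contains hard and soft Bernoulli traps, for which $\alpha_t\asymp(\ln t)^{1/d}$. The second bound in (c) shows that the order $\alpha_t$ cannot be reduced.

Some questions remain. Bernoulli traps show that a radius valid for all potentials must be at least a power of $\ln t$, but we do not claim that the exponent $7$ is optimal. Outside cases (a)--(c), for instance for the almost bounded potentials of \cite{HKM06}, we do not identify the sharp radius. Our centers are defined differently from the process of \cite{BKS18}. We do not extend the scaling limits and aging results of that paper, which include the stability of a single city over time windows of length $o(t)$.

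Section~\ref{s:conn} discusses earlier work and the ideas of the proof. Section~\ref{s:key} reduces both theorems to five propositions. Sections~\ref{s:prep} and~\ref{s:paths} collect properties of the potential and bounds on Green functions. The propositions are proved in Sections~\ref{s:mass}--\ref{s:loc}. The appendix contains a percolation estimate.

\section{Connections and heuristics}\label{s:conn}

\subsection{Relations to earlier work}
Concentration on one site in probability is known for Pareto \cite{KLMS09}, exponential \cite{LM12} and Weibull potentials \cite{ST14,FM14}. For doubly-exponential tails, \cite{GKM07} gave almost sure concentration on $t^{o(1)}$ islands. This was reduced to one island, in probability, in \cite{BKS18}, using the eigenvalue order statistics of \cite{BK16}. To our knowledge, an almost sure two cities theorem for \eqref{PAM} was available only for Pareto potentials; see \cite{S26} for a recent account.

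Among bounded potentials, the best understood case is that of hard Bernoulli traps. Following Sznitman's work \cite{S98} in the continuum, Ding and Xu \cite{DX19,DX20} proved a one-city theorem in probability for the discrete-time walk in $d\ge2$. The shape of that city and the profile inside it were determined in \cite{DX20,DFSX21}. For that model these results describe the city more finely than Theorem~\ref{T2}(c) does.

We use several ideas from these papers. Paths are sorted by the best island they visit, as in \cite{GKM07,BKS18}. From Ding and Xu we take the selection of islands by quantiles, the use of a weighted Green function as travel cost, and the idea that the random \emph{position} of an island breaks ties. They exploit this idea through a quantitative shape theorem. We replace the shape theorem by a porosity argument, modeled on the proof that spheres in doubling geodesic spaces have small volume \cite{B99,T07}. The spectral gap inside an island comes from the inequality of van den Berg and Kesten \cite{BK85}.

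\subsection{Some heuristics}
An island at $z$ with eigenvalue $\gamma$ should carry a mass of about $e^{t\gamma}F_\gamma(0,z)$, where $F_\gamma(0,z)$ is the weight of all paths to $z$, discounted at rate $\gamma$. The logarithm of this mass is linear in $t$. Three cities are thus needed only if three lines nearly pass through a common point. Once the three slopes are given, this is one linear condition on the three intercepts, and $t$ does not appear in it.

The condition forces the island with the middle slope to lie in a thin level set of $\ln F_\gamma(0,\cdot)$. Such a level set has a hole near every point and on every scale, so it fills a tiny fraction of space. The position of an island is essentially independent of its interior and of the rest of the field. Hence triple ties are very unlikely, whatever the law of $\xi$.

It is essential here to keep the exact travel cost. The explicit functional of \cite{BKS18} is only known to approximate $\ln U(t)$ up to an error $t^{1-o(1)}$, whereas ours does so up to $O(\ln t)$.

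\section{Main results from key propositions}\label{s:key}

Adding a constant to $\xi$ does not change $u/U$. We may therefore fix $b>0$ and assume that $\Prob(\xi(0)\le-b)>0$ and $\Prob(\xi(0)\ge b)>0$. Positive constants $c,C$ depend only on $d$ and the law of $\xi(0)$, and may change from line to line.

\subsection{Definition of the cost functional}
Let $T$ be a large power of two. Fix an integer $A$ with $(A-1)(1-d/q)>1$ and put
\begin{gather*}
\ell=\ln T,\qquad h=\lceil\ell^2\rceil,\qquad r=2\lceil\ell^6\rceil,\qquad\Lambda=B_{T^A},\\
w=\bigl\lceil\ell^{1/(2(d+1)^2)}\bigr\rceil,\qquad\vartheta=w^{-d-2},\qquad K=e^{\sqrt w}.
\end{gather*}
Thus $K$ exceeds every power of $\ell$, $K=e^{o(w)}$, and $K^{-c}$ is summable over dyadic $T$ for each $c>0$. The word \emph{eventually} means: almost surely on $\OO$, for all large dyadic $T$ and all $t\in[T,2T]$.

For $V:\Z^d\to[-\infty,\infty)$, let $V_D$ equal $V$ on $D$ and $-\infty$ elsewhere. If $\{V>-\infty\}$ is finite, $\lambda_1(V)$ denotes the top eigenvalue of $\Delta+V$ on that set. With $\tau_y$ the hitting time of $y$, set
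\begin{gather*}
\hk^V_s(x,y)=\E_x\bigl[e^{\int_0^sV(X_v)dv};X_s=y\bigr],\qquad G^V_\mu(x,y)=\int_0^\infty e^{-\mu s}\hk_s^V(x,y)\,ds,\\
F^V_\mu(x,y)=\E_x\bigl[e^{\int_0^{\tau_y}(V(X_s)-\mu)ds};\tau_y<\infty\bigr].
\end{gather*}
All three are taken to be zero if $V(x)$ or $V(y)$ equals $-\infty$.

The \emph{rate} of a site $z$ is
\begin{equation}\label{rate}
\gamma(z)=\inf_{s>0}\frac1s\ln\Bigl(|B_r|\;\hk_s^{\xi_{B_r(z)}}(z,z)\Bigr).
\end{equation}
It is a local eigenvalue that counts only if its eigenfunction is not too small at $z$. Let
\[
a=\inf\{v:\Prob(\xi(0)>v)\le e^{-w}\},\qquad\beta_*=a-\vartheta/4 .
\]
For large $T$ we have $b\le a\le T$, so $\beta_*>0$.

Let $L_0$ be the largest power of two below $e^{c_0w}$, where the small constant $c_0$ is chosen in Lemma~\ref{l:good}. A \emph{scale} is a power of two $L\in[L_0,T^{A-1}]$, and a site $z$ \emph{has scale} $L$ if $L\le|z|<2L$. Define
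\begin{equation}\label{betaL}
\beta_L=\inf\bigl\{\beta\ge\beta_*:\Prob(\gamma(0)>\beta)\le\ell^{11d}L^{-d}\bigr\}.
\end{equation}
This is non-decreasing in $L$, and at most $T^A$ by Assumption~\ref{A1}. We have $\Prob(\gamma(0)>\beta_L)\le\ell^{11d}L^{-d}$. If $\beta_L>\beta_*$, then also $\Prob(\gamma(0)\ge\beta_L)\ge\ell^{11d}L^{-d}$.

A \emph{level} is a number $\beta\in[\beta_*,2T^A]$. For a level $\beta$ we suppress the sites of higher rate by putting
\[
\xi^\beta(x)=\begin{cases}\xi(x),&x\in\Lambda,\ \gamma(x)\le\beta,\\ \xi(x)\wedge(-T^2),&x\in\Lambda,\ \gamma(x)>\beta,\\-\infty,&x\notin\Lambda.\end{cases}
\]
We write $G_\beta$ and $F_\beta$ for $G^V_\mu$ and $F^V_\mu$ with $V=\xi^\beta$ and $\mu=\beta+1/T$. For $z\in\Lambda$ such that $\gamma(z)>\beta_*$ is a level, the \emph{cost functional} is
\begin{equation}\label{Psi}
\Psi_t(z)=t\gamma(z)+\ln F_{\gamma(z)}(0,z).
\end{equation}
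Such a site is \emph{relevant} at time $t$ if $\Psi_t(z)\ge\ln U(t)-\ell^2$. A site is a \emph{candidate} if it has a scale $L$ and $\gamma(z)>\beta_L$. Being a candidate is a local property and does not involve $t$.

\subsection{Key propositions}

\begin{proposition}[Mass decomposition]\label{p:mass}
Eventually the following hold. Relevant sites exist. Each relevant site $z$ has a scale $L$ and satisfies $\gamma(z)>\beta_L+1/T$ and $|\Psi_t(z)-\ln U(t)|\le\ell^2$. The mass of $u(\cdot,t)$ at distance more than $3r$ from the relevant sites is at most $e^{-2\ell^2/3}U(t)$.
\end{proposition}

\begin{proposition}[Separation]\label{p:sep}
Eventually, the distance between any two candidates is either at most $2r$ or larger than $\ell^8$.
\end{proposition}

Let $\TT^k_t$ be the event that there are $k$ candidates, at mutual distances larger than $4r$, whose values of $\Psi_t$ are finite and within $2\ell^2$ of each other.

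\begin{proposition}[Ties]\label{p:ties}
There are events $\EE_T$ with $\Prob(\EE_T^c)\le K^{-1/2}$ such that, for large $T$,
\[
\Prob\Bigl(\EE_T\cap\bigcup_{t}\TT^3_t\Bigr)\le K^{-c}\qquad\text{and}\qquad\sup_t\,\Prob\bigl(\EE_T\cap\TT_t^2\bigr)\le K^{-c}.
\]
\end{proposition}

\begin{proposition}[Local profile]\label{p:prof}
Eventually, for each relevant site $z$ and $Q=B_{\varrho_t}(z)$, the eigenvalue $\lambda_1(Q)$ is simple and
\[
\Bigl\|u(\cdot,t)\mathbf 1_Q-\varphi_{t,z}\sum_{x\in Q}u(x,t)\Bigr\|_1\le e^{-\ell^2}U(t).
\]
\end{proposition}

\begin{proposition}[Localization]\label{p:loc}
Eventually, for each relevant site $z$ there is a point $Y$ such that $\varphi=\varphi_{t,z}$ satisfies the following in the three cases of Theorem~\ref{T2}.
\begin{enumerate}
\item[(a)] $\sum_{|x-Y|>R}\varphi(x)\le Ce^{-cR}$ for all $R\ge0$.
\item[(b)] $\varphi(Y)\to1$ as $t\to\infty$, uniformly in $z$.
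\item[(c)] $\sum_{|x-Y|>R\alpha_t}\varphi(x)\le Ce^{-cR}$ for all $R\ge0$, and $\max\varphi\le C\alpha_t^{-d}$.
\end{enumerate}
\end{proposition}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorem~\ref{T1}]
For $t\in[T,2T)$ choose, by a fixed rule, a maximal set of relevant sites at mutual distances larger than $4r$. By Propositions~\ref{p:mass} and~\ref{p:ties} and the Borel--Cantelli lemma, this set eventually has one or two elements. (If it does not, define the processes arbitrarily, with $\pi_t=1$.)

If it has one element, call it $Z^1_t=Z^2_t$ and put $\pi_t=1$. If it has two, they are more than $\ell^8$ apart by Proposition~\ref{p:sep}, so the boxes of radius $\varrho_t$ around them are disjoint. Let $Z^1_t$ be the one whose box has more mass, let $Z^2_t$ be the other, and let $\pi_t$ be the share of the first box in the mass of both. In either case the boxes contain every site within distance $3r$ of a relevant site. Now (i) follows from Propositions~\ref{p:mass} and~\ref{p:prof}. We have also obtained the separation in (ii).

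Eventually, $\pi_t<1$ implies $\EE_T\cap\TT^2_t$. With Proposition~\ref{p:ties} this gives the last assertion of the theorem. By Fubini's theorem,
\[
\Ex\sum_T\frac1T\int_T^{2T}\mathbf 1_{\EE_T\cap\TT^2_t}\,dt\le\sum_TK^{-c}<\infty,
\]
and (iii) follows.

Finally, suppose that $\liminf\pi_t>\frac12$. The map $t\mapsto u(\cdot,t)/U(t)$ is continuous in $\ell^1(\Z^d)$, because $u$ is a locally uniform limit of solutions in finite boxes; see \eqref{trunc}. Fix a large $t$. For $t'$ near $t$, both $B_{\varrho_t}(Z^1_t)$ and $B_{\varrho_{t'}}(Z^1_{t'})$ carry more than half of the mass at time $t'$. Hence $|Z^1_t-Z^1_{t'}|\le3\varrho_t$.

By Proposition~\ref{p:sep}, being within distance $2r$ is an equivalence relation on the candidates. The class of $Z^1_t$ is then locally constant on $[T,2T)$, and therefore constant. So $|Z^1_{2T}-Z^1_T|\le C\ell^7$ for all large $T$, which gives $|Z^1_T|=O(\ell^8)$. This contradicts $|Z^1_T|\ge L_0$.
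\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
Let $Y^i_t$ be the point that Proposition~\ref{p:loc} assigns to $Z^i_t$, and apply Theorem~\ref{T1}(i). In case (c) note that $\alpha_t=(\ln t)^{1/(2\nu)+o(1)}$, so the error in Theorem~\ref{T1}(i) is $o(\alpha_t^{-d})$.
\end{proof}

\section{Preparations}\label{s:prep}

\subsection{Potentials and eigenvalues}

\begin{lemma}[Rates]\label{l:rate}
The rate $\gamma(z)$ is a non-decreasing function of $\xi$ restricted to $B_r(z)$. It satisfies $\gamma(z)\le\lambda_1(B_r(z))\le\max_{B_r(z)}\xi$ and $\hk^\xi_s(z,z)\ge e^{s\gamma(z)}/|B_r|$ for all $s\ge0$. If $\diam D\le r$, then $\lambda_1(D)\le\max_D\gamma$.
\end{lemma}

\begin{proof}
Only the last claim does not follow directly from \eqref{rate}. Let $z$ maximize the $\ell^2$-normalized principal eigenfunction of $D$. Then $\hk^{\xi_D}_s(z,z)\ge e^{s\lambda_1(D)}/|D|$ for all $s$, and $D\subset B_r(z)$.
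\end{proof}

We will twice use the following bound. For $N>0$ and $\{V>-\infty\}$ finite,
\begin{equation}\label{deep}
\lambda_1(V_D)\le\beta\ \text{ and }\ V\le\beta-N\text{ off }D\quad\Longrightarrow\quad\lambda_1(V)\le\beta+4d^2/N .
\end{equation}
Indeed, split a test function $\phi$ into its parts $\phi_1$ on $D$ and $\phi_2$ off $D$. Then
\[
\langle\phi,(\Delta+V-\beta)\phi\rangle\le4d\|\phi_1\|_2\|\phi_2\|_2-N\|\phi_2\|_2^2\le4d^2\|\phi_1\|_2^2/N .
\]

The next lemma is the van den Berg--Kesten inequality. We include their argument, since our variables are not Bernoulli.

\begin{lemma}[Disjoint occurrence]\label{l:BK}
Let $\Phi$ be a non-decreasing measurable function of finitely many coordinates of the field. Then
\[
\Prob\bigl(\exists\text{ disjoint }D,D':\ \Phi(\xi_D)>\beta,\ \Phi(\xi_{D'})>\beta\bigr)\le\Prob(\Phi(\xi)>\beta)^2 .
\]
\end{lemma}

\begin{proof}
In the condition on $D'$, replace $\xi$ by an independent copy $\xi'$, one site at a time. Consider the step at a site $x$ and fix all other variables. Let $J$, respectively $J'$, be the set of values at $x$ for which some pair with $x\notin D'$, respectively $x\notin D$, is successful. Both are increasing subsets of $[-\infty,\infty)$, so one contains the other. The step changes the event $\{\xi(x)\in J\cup J'\}$ into $\{\xi(x)\in J\}\cup\{\xi'(x)\in J'\}$, which is at least as likely. The final event implies $\Phi(\xi)>\beta$ and $\Phi(\xi')>\beta$.
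\end{proof}

Call a site $x$ \emph{regular} if $\xi(x)\le a$ and $\min_{B_w(x)}\xi\le-b$. A site is irregular with probability at most $e^{-cw}$.

\begin{lemma}\label{l:reg}
For large $T$, every finite set $D$ of regular sites has $\lambda_1(D)\le a-\vartheta$. On the other hand, $\Prob(\gamma(0)\ge a-\vartheta/8)\ge e^{-C\sqrt\ell}$.
\end{lemma}

\begin{proof}
Let $\phi$ be supported in $D$. Join each $x\in D$ by a shortest path to a site $y\in B_w(x)$ with $\xi(y)\le-b$. Then $\phi(x)^2\le2\phi(y)^2+2dw\sum_e(\nabla_e\phi)^2$, where the sum runs over the edges of that path. Each edge and each $y$ is used at most $Cw^d$ times. Hence
\[
\|\phi\|_2^2\le Cw^{d+1}\Bigl(\|\nabla\phi\|_2^2+2b\sum_{y:\,\xi(y)\le-b}\phi(y)^2\Bigr)\le Cw^{d+1}\langle\phi,(a-\Delta-\xi)\phi\rangle,
\]
which proves the first claim.

Let $k=w^{d+2}$. Since $\Prob(\xi(0)\ge a)\ge e^{-w}$, we have $\xi\ge a$ on $B_k$ with probability at least $e^{-w|B_k|}\ge e^{-C\sqrt\ell}$. On this event $\lambda_1(B_k)\ge a-Ck^{-2}\ge a-\vartheta/8$. By Lemma~\ref{l:rate}, some site of $B_k$ then has at least this rate. A union bound over $B_k$ completes the proof.
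\end{proof}

\subsection{The good event}
For $d\ge2$, call a site \emph{open} if $\xi\ge-M$ there, with $M$ the constant of Lemma~\ref{l:perc}. Let $\CC$ be the set of sites that are joined by an open path to some site at distance $h$. For $d=1$ put $\CC=\Z$. In both cases $\{y\in\CC\}$ is an increasing event that depends only on $B_h(y)$ and has probability at least $c$.

Let $C_0$ be the constant of Lemma~\ref{l:perc}, with $C_0=1$ if $d=1$, and put $C_*=10C_0+4$. Let $\hat\tau_n$ be the first time that the walk is at distance $n$ from its starting point. Finally let $\Phi_x(\xi)=\max_{y\in B_{\ell^8}(x)}\gamma(y)$, regarded as a function of the field. We define $\EE_T$ as the event that all of the following hold.
\begin{enumerate}
\item[(E1)] $\xi\le T^A$ on $B_{2T^A}$.
\item[(E2)] All sites of $B_{3L_0}$ are regular. Every subset of $\Lambda$ of diameter at most $r$ contains at most $\ell^2$ irregular sites.
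\item[(E3)] For all $x\in\Lambda$ and all integers $j\ge0$ and $n\ge h$,
\[
\E_x\Bigl[\exp\Bigl\{-\int_0^{\hat\tau_n}(j-\xi(X_s))^+ds\Bigr\}\Bigr]\le(2+j)^{-c_1n}.
\]
\item[(E4)] Every path in $\Lambda\cap\{\xi>-\infty\}$ of diameter at least $h$ meets $\CC$. If $d\ge2$, any $x,y\in\CC\cap\Lambda$ are joined by an open path of length at most $C_0(|x-y|+h)$.
\item[(E5)] For each scale $L$, at most $K$ sites of $B_{C_*L}$ have rate above $\beta_L$.
\item[(E6)] For each scale $L$ with $\beta_L>\beta_*$, some $y\in\CC\cap B_{L/\ell^2}$ has $\gamma(y)\ge\beta_L$. If $d=1$, there is such a $y$ on each side of the origin.
\item[(E7)] For each scale $L$ and each $x\in B_{2L}$, there are no disjoint sets $D,D'$ with $\Phi_x(\xi_D)>\beta_L$ and $\Phi_x(\xi_{D'})>\beta_L$.
\end{enumerate}

\begin{lemma}\label{l:good}
If $c_0$ and $c_1$ are small enough, then $\Prob(\EE_T^c)\le K^{-1/2}$ for large $T$. In particular, $\EE_T$ holds eventually.
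\end{lemma}

\begin{proof}
(E1) fails with probability at most $CT^{A(d-q)}$.

The first part of (E2) fails with probability at most $CL_0^de^{-cw}$, which is at most $e^{-cw/2}$ if $c_0$ is small. Among any $\ell^2$ sites we can find $\lceil\ell\rceil$ at mutual distances larger than $2w$, and these are irregular independently. So the second part fails with probability at most $|\Lambda|(|B_r|e^{-cw})^{\ell}\le1/T$.

For (E3), note that the walk completes a holding time at each of at least $n$ distinct sites before $\hat\tau_n$. The mean of the left side is therefore at most $q_j^n$, where $q_j=\Ex[2d/(2d+(j-\xi(0))^+)]$. Now $q_j\le q_0<1$, and $q_j\le C/j$ because $\Ex\,\xi(0)^+<\infty$. Thus $q_j\le(2+j)^{-2c_1}$ for a small $c_1$. By Markov's inequality and a sum over $x,j,n$, (E3) fails with probability at most $1/T$.

(E4) is trivial for $d=1$ and is Lemma~\ref{l:perc} for $d\ge2$. There are $O(\ell)$ scales, so by Markov's inequality (E5) fails with probability at most $\ell^C/K$.

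For (E6), Harris' inequality gives $\Prob(y\in\CC,\,\gamma(y)\ge\beta_L)\ge c\ell^{11d}L^{-d}$. These events are independent for $y\in3r\Z^d$. There are at least $c(L/\ell^8)^d$ such $y$ in $B_{L/\ell^2}$, and in each half of it if $d=1$. So (E6) fails with probability at most $C\ell e^{-c\ell^{3}}$.

By Lemma~\ref{l:BK}, (E7) fails with probability at most $\sum_LCL^d(\ell^CL^{-d})^2\le\ell^CL_0^{-d}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:sep}]
Let $z,z'$ be candidates, and let the scale $L$ of $z$ be the smaller of their two scales. Both rates exceed $\beta_L$. If $2r<|z-z'|\le\ell^8$, then the sets $B_r(z)$ and $B_r(z')$ contradict (E7) with $x=z$.
\end{proof}

\section{Path expansions}\label{s:paths}

Suppose that $\{V>-\infty\}$ is finite and $V<2d+\mu$. Integrating out the holding times shows that $G=G^V_\mu$ is a sum over paths:
\[
G(x,y)=\sum_{x=x_0\sim x_1\sim\dots\sim x_n=y}\ \prod_{i=0}^n\frac1{2d+\mu-V(x_i)} .
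\]
Similarly, $F=F^V_\mu$ is the sum over the paths that visit $y$ only at their end, with the last factor omitted. Cutting paths gives
\begin{gather}
G(x,y)=G(y,x)=F(x,y)G(y,y),\qquad G(x,y)\ge F(x,v)G(v,y),\label{G1}\\
G(x,y)\le\sum_{v\in S}F(x,v)G(v,y)\quad\text{if all paths of positive weight from $x$ to $y$ meet }S.\label{G2}
\end{gather}
Also $F(x,y)\le\sum_{y'\sim y}G(x,y')$ for $x\ne y$. The function $G$ is finite if and only if $\mu>\lambda_1(V)$. In that case $G\le(\mu-\lambda_1(V))^{-1}$ and $\hk_s^V(y,y)\le e^{s\mu}$, so the Markov property at $\tau_y$ gives
\begin{equation}\label{G3}
\hk^V_s(x,y)\le e^{s\mu}F(x,y).
\end{equation}
For a level $\beta$ put $m_\beta=\ln(2+\beta)$, so that $c\le m_\beta\le C\ell$.

\begin{lemma}[Decay]\label{l:decay}
For large $T$ the following holds on $\EE_T$. Let $\beta$ be a level and let $V\le\xi_\Lambda$ satisfy $\lambda_1(V_D)\le\beta+1/(2T)$ whenever $\diam D\le r$. Put $\mu=\beta+1/T$. Then $\lambda_1(V)<\mu$ and
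\begin{equation}\label{decay}
G^V_\mu(x,y)\vee F^V_\mu(x,y)\le CT\exp\bigl\{-c\,m_\beta(|x-y|-2r)^+\bigr\}.
\end{equation}
In particular, $G_\beta$ and $F_\beta$ obey this bound.
\end{lemma}

\begin{proof}
The last sentence follows from the rest, because $V=\xi^\beta$ satisfies the hypothesis by Lemma~\ref{l:rate} and \eqref{deep}. Applying the hypothesis to single sites shows that $V<2d+\mu$.

\emph{Step 1: regular domains.} Suppose that $V=-\infty$ at all irregular sites. Then $\lambda_1(V)\le a-\vartheta$ by Lemma~\ref{l:reg}. Put $\mu_1=a-\vartheta/2$ and $\mu_2=2\mu-\mu_1$. Since $\beta\ge\beta_*$, we have $\mu_2\ge a\vee\beta$. By the Cauchy--Schwarz inequality and \eqref{G1},
\[
G^V_\mu(x,y)^2\le G^V_{\mu_1}(x,y)\,G^V_{\mu_2}(x,y)\le2\vartheta^{-2}F^V_{\mu_2}(x,y).
\]
Moreover $V-\mu_2\le-(\lfloor\beta\rfloor-\xi)^+$ everywhere. So $F^V_{\mu_2}\le1$, and (E3) applies when $|x-y|\ge h$. We obtain
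\[
G^V_\mu(x,y)\le K_0e^{-m|x-y|},\qquad\text{where }m=c\,m_\beta\text{ and }K_0=e^{C\ell^3}.
\]

\emph{Step 2: small domains.} Suppose that $\{V>-\infty\}$ has diameter at most $r$. Then $G_\mu^V\le2T$. We show that $G^V_\mu(x,y)\le K_ne^{-m|x-y|}$ if this set contains $n\le\ell^2$ irregular sites, by induction on $n$.

A path either avoids the irregular sites, or has a first irregular site $v$. In the second case, cut it at its first and its last visit to $v$. The first piece is controlled by Step 1. The middle piece has total weight $G^V_\mu(v,v)\le2T$. The last piece avoids $v$ and is controlled by the induction hypothesis. So we can take
\[
K_n=K_0+n\,(2de^mK_0)(2T)(2de^mK_{n-1})\le e^{C\ell^3}K_{n-1}.
\]
By (E2) it follows that $G^V_\mu(x,y)\le e^{C\ell^5-m|x-y|}$.

\emph{Step 3: general domains.} By Step 2 and $r\ge\ell^6$, the paths that start at a site $x$ and are stopped on leaving $B_{r/2}(x)$ have total weight at most $e^{-mr/3}$. Cut a path from $x$ to $y$ into successive pieces of this kind, followed by a remainder that stays in one box. The remainders have total weight at most $2T$. If there are $k$ complete pieces, then $|x-y|\le(k+1)r$. Summing over $k$ gives
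\[
G^V_\mu(x,y)\le4T\exp\{-\tfrac m3(|x-y|-r)^+\}.
\]
Hence $\lambda_1(V)<\mu$, and the bound on $F^V_\mu$ follows from that on $G^V_\mu$.
\end{proof}

Lower bounds on $G_\beta$ and $F_\beta$ will come from single self-avoiding paths. The factor of a site $x\in\Lambda$ in their path sums is at least
\begin{equation}\label{step}
\frac{e^{-C\ell}}{1+\xi(x)^-}\quad\text{in general},\qquad e^{-Cm_\beta}\quad\text{if $x$ is open and $\gamma(x)\le\beta$}.
\end{equation}

\section{Mass decomposition}\label{s:mass}

Write $u_\Lambda(x,s)=\hk^{\xi_\Lambda}_s(0,x)$. The first lemma compares the solution with the cost functional in both directions.

\begin{lemma}\label{l:env}
For large $T$ the following hold on $\EE_T$, for all $s\le2T$ and all levels $\beta$.
\begin{enumerate}
\item[(i)] If $z\in\Lambda$ and $\beta\le\gamma(z)+1/T$, then $e^{s\beta}F_\beta(0,z)\le CT\,U(s)$.
\item[(ii)] For all $x\in\Lambda$,
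\[
u_\Lambda(x,s)\le e^2\Bigl(e^{s\beta}F_\beta(0,x)+\sum_{z\in\Lambda:\,\gamma(z)>\beta}e^{\Psi_s(z)}F_{\gamma(z)}(z,x)\Bigr).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(i) With $\mu=\beta+1/T$ we have
\[
e^{s\mu}F_\beta(0,z)=\E_0\Bigl[e^{\int_0^{\tau_z}\xi^\beta(X_v)dv}\,e^{(s-\tau_z)\mu};\,\tau_z<\infty\Bigr].
\]
On $\{\tau_z\le s\}$, Lemma~\ref{l:rate} gives $e^{(s-\tau_z)\mu}\le e^4|B_r|\,\hk^\xi_{s-\tau_z}(z,z)$. As $\xi^\beta\le\xi$, this event contributes at most $e^4|B_r|\,u(z,s)$. By the Markov property at time $s$, the event $\{\tau_z>s\}$ contributes at most $\sum_yu(y,s)F_\beta(y,z)$. This is at most $CT\,U(s)$ by \eqref{decay}.

(ii) If a trajectory in $\Lambda$ visits no site of rate above $\beta$, then $\xi=\xi^\beta$ along it, and \eqref{G3} gives the first term. Otherwise let $z$ be a visited site of maximal rate. Then $\xi=\xi^{\gamma(z)}$ along the trajectory. The Markov property at $\tau_z$ and \eqref{G3} bound the contribution of these trajectories by $e^{s(\gamma(z)+1/T)}F_{\gamma(z)}(0,z)F_{\gamma(z)}(z,x)$.
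\end{proof}

In particular, $\Psi_t(z)\le\ln U(t)+C\ell$ wherever $\Psi_t$ is defined. Let $L_1$ be the scale in $[T^{\eps_0},2T^{\eps_0})$, where $\eps_0>0$ is a small constant. Lemma~\ref{l:reg} and \eqref{betaL} give $\beta_{L_1}\ge a-\vartheta/8$.

\begin{lemma}[Lower bounds on the total mass]\label{l:low}
Eventually,
\begin{equation}\label{floor}
\ln U(t)\ge t\beta_{L_1}-2\sqrt T\ge t\beta_*+T^{2/3}.
\end{equation}
Moreover, for each scale $L$, each level $\beta\le\beta_L+1/T$ and each $x$ with $|x|\ge L/2$,
\begin{equation}\label{record}
e^{t\beta}F_\beta(0,x)\le e^{-cL}U(t).
\end{equation}
\end{lemma}

\begin{proof}
Let $L$ be a scale with $\beta_L>\beta_*$ and let $y$ be as in (E6). If $d\ge2$, then on $\OO$ a fixed finite path in $\{\xi>-\infty\}$ joins the origin to the infinite open cluster, which is a subset of $\CC$. By (E4) and \eqref{step}, eventually
\begin{equation}\label{travel}
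F_\beta(0,y)\ge e^{-CL/\ell}\qquad\text{for all levels }\beta .
\end{equation}
If $d=1$, then a.s.\ $\ln(1+\xi(x)^-)\le|x|^{1/\delta}$ for all large $|x|$, so eventually $F_\beta(0,y)\ge\exp\{-CL^{1+1/\delta}\}$. In both cases $F_\beta(0,y)\ge e^{-\sqrt T}$ for $L=L_1$, provided that $\eps_0$ is small. Lemma~\ref{l:env}(i) with $z=y$ and $\beta=\beta_{L_1}$ now gives \eqref{floor}.

We turn to \eqref{record}. By \eqref{decay} we have $F_\beta(0,x)\le e^{-cL}$. If $\beta_L=\beta_*$, the claim thus follows from \eqref{floor}. Otherwise $e^{t\beta}F_\beta(0,y)\le CT\,U(t)$ by Lemma~\ref{l:env}(i), and it suffices to show that $F_\beta(0,x)\le e^{-cL}F_\beta(0,y)$. For $d\ge2$ this follows from \eqref{travel}. For $d=1$ take $y$ between $0$ and $x$. Then $F_\beta(0,x)=F_\beta(0,y)F_\beta(y,x)$, and \eqref{decay} applies to the second factor.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:mass}]
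Almost surely $\max_{B_n}\xi\le n^{d/q}$ for all large $n$. The number of jumps of $X$ up to time $s$ is Poisson with mean $2ds$. Sorting trajectories by their maximal distance from the origin, we get, eventually and for all $s\le2T$,
\begin{equation}\label{trunc}
\|u(\cdot,s)-u_\Lambda(\cdot,s)\|_1\le\sum_{n>T^A}e^{2Tn^{d/q}}\Bigl(\frac{4edT}n\Bigr)^n\le e^{-T}.
\end{equation}

Apply Lemma~\ref{l:env}(ii) with $\beta=\beta_*$ and $s=t$, and sum over $x$. By \eqref{decay} and \eqref{floor}, the first term contributes at most $T^Ce^{-T^{2/3}}U(t)$. The sites $z$ that are not relevant contribute at most $T^Ce^{-\ell^2}U(t)$. The pairs with $z$ relevant and $|x-z|>3r$ contribute at most $T^Ce^{-cr}U(t)$. This proves the bound on the mass, and shows that relevant sites exist.

Let $z$ be relevant. Then $|\Psi_t(z)-\ln U(t)|\le\ell^2$ by Lemma~\ref{l:env}(i). We have $|z|\ge L_0$, since otherwise (E2) and Lemma~\ref{l:reg} would give $\gamma(z)\le a-\vartheta<\beta_*$. If $|z|\ge T^{A-1}$, then
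\[
\Psi_t(z)\le2T(2|z|)^{d/q}+C\ell-c(|z|-2r)<0
\]
by the choice of $A$, which is incompatible with \eqref{floor}. So $z$ has a scale $L$. Finally, if $\gamma(z)\le\beta_L+1/T$, then \eqref{record} gives $\Psi_t(z)\le\ln U(t)-cL$, and $z$ is not relevant.
\end{proof}

\section{Analysis of the cost functional}\label{s:cost}

This section proves Proposition~\ref{p:ties}. Throughout, $T$ is large.

\subsection{Level sets are porous}

\begin{lemma}\label{l:por}
On $\EE_T$, let $L$ be a scale, $\beta\ge\beta_L$ a level and $J\subset\R$ an interval of length $K^3$. Then the set
\[
\mathcal L=\{y\in\CC:\ L/2\le|y|\le3L,\ \ln G_\beta(0,y)\in J\}
\]
has at most $L^de^{-cw}$ elements.
\end{lemma}

\begin{proof}
Put $f(y)=\ln G_\beta(0,y)$. If $d=1$ and $y$ lies between $0$ and $y'$, then $G_\beta(y',0)=F_\beta(y',y)G_\beta(y,0)$. By \eqref{decay}, $f(y')\le f(y)+Cr-c|y-y'|$. Hence $|\mathcal L|\le CK^3$, which suffices because $L\ge L_0$.

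Let $d\ge2$. By (E4), any $y,y'\in\CC\cap B_{4L}$ are joined by a self-avoiding open path in $B_{C_*L}$ of length at most $C_0(|y-y'|+h)$. By (E5), at most $K$ of its sites have rate above $\beta$. From \eqref{G1} and \eqref{step} we get
\begin{equation}\label{lip}
f(y')\ge f(y)-C_2m_\beta|y-y'|-K^2 .
\end{equation}

Next take $y\in\mathcal L$ and an integer $n\in[K^4,L/4]$. By (E4), every path of positive weight from $y$ to $0$ meets $\CC\cap\{v:n-h\le|v-y|\le n\}$. By \eqref{G2} and \eqref{decay}, some $v$ in this set satisfies
\begin{equation}\label{ascent}
f(v)\ge f(y)+c_2m_\beta n .
\end{equation}
The same factor $m_\beta$ appears in \eqref{lip} and \eqref{ascent}, so the following $\eps$ does not depend on $\beta$ or $T$. Put $\eps=1\wedge c_2/(2C_2)$. Each $y'\in\CC\cap B_{4L}\cap B_{\eps n}(v)$ has
\[
f(y')\ge f(y)+\tfrac12c_2m_\beta n-K^2>f(y)+K^3 .
\]
Thus $B_{\eps n}(v)$ is disjoint from $\mathcal L$, and it is contained in $B_{2n}(y)$.

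Fix an integer $k\ge100/\eps$. Take a cube whose side $N\in[20K^4,L]$ is a power of $k$, and cut it into $k^d$ equal subcubes. We claim that one of them misses $\mathcal L$. Put $n=\lfloor N/10\rfloor$. If no point of $\mathcal L$ lies within distance $n$ of the center, the claim is clear. Otherwise, the hole just constructed for such a point lies inside the cube and contains a subcube.

Cover $B_{3L}$ by a bounded number of cubes of the largest admissible side, and iterate the claim. Each iteration removes a fraction $k^{-d}$ of the remaining volume. Therefore $|\mathcal L|\le CL^d(K^4/L)^c\le L^de^{-cw}$.
\end{proof}

\subsection{Resampling an island}
If $d=1$, call $z$ \emph{passable} when $\ln(1+\xi^-)\le K$ on $B_{5r}(z)$. If $d\ge2$, every site is passable. On $\EE_T$, if $z$ is passable and has a scale, then (E4), \eqref{step} and \eqref{decay} give, for all levels $\beta$,
\begin{equation}\label{harnack}
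e^{-K^2}\le F_\beta(v,v'),\ G_\beta(v,v')\le CT\qquad\text{for }v,v'\in\CC\cap B_{5r}(z).
\end{equation}
In the rest of this section, a superscript on $G_\beta$, $F_\beta$, $\Psi_t$, $\gamma$ or $\CC$ names the field from which the object is built. The symbol $O(\cdot)$ stands for a deterministic bound.

\begin{lemma}\label{l:surg}
Let $\xi,\eta\in\EE_T$ agree off $B_{2r}(z)$, where $z$ has a scale and is passable for both fields.
\begin{enumerate}
\item[(i)] For every level $\beta$ and every $y\notin B_{4r}(z)$, we have $\ln F^\xi_\beta(0,y)=\ln F^\eta_\beta(0,y)+O(K^2)$. The same holds for $G_\beta$.
\item[(ii)] Suppose that $\beta=\gamma^\xi(z)>\beta_*$ and $F^\xi_\beta(0,z)>0$. Then there is $v\in\CC^\eta\cap B_{5r}(z)$ with
\[
\ln F^\xi_\beta(0,z)=\mathcal A+\ln G^\eta_\beta(0,v)+O(K^2),
\]
where $\mathcal A$ is a fixed function of $(\xi(z+x))_{x\in B_{2r}}$.
\end{enumerate}
\end{lemma}

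\begin{proof}
We omit the index $\beta$ on $F$ and $G$.

(i) Off $B_{3r}(z)$ the potentials $\xi^\beta$ and $\eta^\beta$ agree, and so do the sets $\CC^\xi$ and $\CC^\eta$. Let $S=\CC\cap(B_{4r}(z)\setminus B_{3r}(z))$ and take $x,y\notin B_{4r}(z)$. Consider a path from $x$ to $y$ that has positive weight for $\xi$ and enters $B_{3r}(z)$. By (E4) it meets $S$ before its first entrance and after its last exit. Cutting it at its first and last visits to $S$, we get
\[
G^\xi(x,y)\le G^\eta(x,y)+\sum_{v,v'\in S}F^\eta(x,v)\,G^\xi(v,v')\,F^\eta(y,v').
\]
Using \eqref{G1} twice gives $G^\eta(x,y)\ge F^\eta(x,v)\,G^\eta(v,v')\,F^\eta(y,v')$. With \eqref{harnack} we conclude that $G^\xi(x,y)\le e^{2K^2}G^\eta(x,y)$. The roles of $\xi$ and $\eta$ can be exchanged. The claim for $F$ follows from $F(0,y)=G(0,y)/G(y,y)$.

(ii) We work with the field $\xi$. Let $S_0=\CC\cap B_h(z)$, and let $F^\circ$ be the sum defining $F$, restricted to paths in $B_h(z)$. By (E4), a path of positive weight from $z$ to $0$ meets $S_0$ before it leaves $B_h(z)$. Hence
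\[
\max_{v'\in S_0}F^\circ(z,v')G(v',0)\le G(z,0)\le\sum_{v'\in S_0}F^\circ(z,v')G(v',0).
\]
Such a path also meets $S$, so we can pick $v\in S$. By \eqref{G1} and \eqref{harnack}, $|\ln G(v',0)-\ln G(v,0)|\le K^2$ for all $v'\in S_0$.

Since $\xi^\beta(z)=\xi(z)$, the first step of the path sum gives
\[
(2d+\beta+1/T-\xi(z))\,G(z,z)=1+\sum_{y\sim z}G(y,z)\in[1,CT].
\]
Now use $F(0,z)=G(z,0)/G(z,z)$, and apply (i) to $G(0,v)$. This proves the claim with
\[
\mathcal A=\ln(2d+\beta+1/T-\xi(z))+\ln\max_{v'\in S_0}F^\circ(z,v').
\]
The number $\beta$, the set $S_0$ and the restriction of $\xi^\beta$ to $B_h(z)$ are all determined by $\xi$ on $B_{2r}(z)$.
\end{proof}

\subsection{Proof of Proposition~\ref{p:ties}}
Let $\mathcal B_z$ be the event that $\EE_T$ holds and that, for some $t$, the site $z$ belongs to a triple $z_1,z,z_3$ as in $\TT^3_t$ with $\gamma(z_1)\ge\gamma(z)\ge\gamma(z_3)$. It suffices to show, for each scale $L$, that the sum of $\Prob(\mathcal B_z)$ over the sites of scale $L$ is at most $K^{-c}$.

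Let $\eta$ and $\zeta$ be independent copies of $\xi$. Let $\xi^{[z]}$ equal $\zeta(\cdot-z)$ on $B_{2r}(z)$ and $\eta$ elsewhere. Each $\xi^{[z]}$ has the law of $\xi$. Its rate at $z$ is $\beta:=\gamma^\zeta(0)$, which does not depend on $z$. If $\xi^{[z]}\in\mathcal B_z$, then $\beta>\beta_L$.

Call $z$ \emph{exceptional} if $\eta\notin\EE_T$, or $z$ is not passable for $\eta$, or $0$ is not passable for $\zeta$. The first two events are independent of $\zeta$, and the third is decreasing in $\zeta$. By Harris' inequality and Assumption~\ref{A2},
\begin{equation}\label{exc}
\Prob(\beta>\beta_L,\ z\text{ exceptional})\le\ell^{11d}L^{-d}K^{-c}.
\end{equation}

Now fix $\eta$ and $\zeta$. We count the non-exceptional sites $z$ of scale $L$ for which $\xi^{[z]}\in\mathcal B_z$. Take such a site, with its partners $z_1,z_3$ and its time $t$. The partners lie outside $B_{4r}(z)$, so they have the same rates for $\eta$ as for $\xi^{[z]}$. In particular they are candidates of $\eta$. Choose $\kappa\in[0,1]$, as a function of $\beta$ and these two rates, such that
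\[
\beta=\kappa\gamma^\eta(z_1)+(1-\kappa)\gamma^\eta(z_3).
\]
For the field $\xi^{[z]}$ we have $\Psi_t(z)=\kappa\Psi_t(z_1)+(1-\kappa)\Psi_t(z_3)+O(\ell^2)$, and the terms containing $t$ cancel in this relation. By Lemma~\ref{l:surg}, some $v\in\CC^\eta\cap B_{5r}(z)$ therefore satisfies
\begin{equation}\label{window}
\ln G^\eta_\beta(0,v)=\kappa\Psi_0^\eta(z_1)+(1-\kappa)\Psi^\eta_0(z_3)-\mathcal A(\zeta)+O(K^2).
\end{equation}

Up to the error term, the right side of \eqref{window} depends on $\eta,\zeta,z_1,z_3$, but not on $z$ or $t$. By (E5), the field $\eta$ has at most $C\ell K$ candidates. Lemma~\ref{l:por} then shows that the number of sites $z$ being counted is at most
\[
(C\ell K)^2\,|B_{5r}|\,L^de^{-cw}\le L^dK^{-1}.
\]
This number is zero unless $\beta>\beta_L$, which has probability at most $\ell^{11d}L^{-d}$. Taking expectations and adding \eqref{exc}, we obtain
\[
\sum_{L\le|z|<2L}\Prob(\mathcal B_z)\le C\ell^{11d}(K^{-1}+K^{-c}).
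\]
This proves the first bound.

For the second bound $t$ is fixed and $z$ has a single partner $z_1$. The same argument applies, with \eqref{window} replaced by
\[
\ln G^\eta_\beta(0,v)=\Psi^\eta_t(z_1)-t\beta-\mathcal A(\zeta)+O(K^2).\qquad\qed
\]

\section{Local profiles}\label{s:prof}

\begin{proof}[Proof of Proposition~\ref{p:prof}]
Let $z$ be relevant, of scale $L$, and let $Q=B_{\varrho_t}(z)$. Then $Q\subset\Lambda$ and $0\notin Q$. We first show that
\begin{equation}\label{gap}
\lambda_2(Q)<\beta_L+1/T<\lambda_1(Q).
\end{equation}
The second inequality holds because $\lambda_1(Q)\ge\gamma(z)$.

Suppose that the first fails. Let $\phi_1\ge0$ and $\phi_2\perp\phi_1$ be eigenfunctions for $\lambda_1(Q)$ and $\lambda_2(Q)$. If $\phi_2$ takes both signs, put $D=\{\phi_2>0\}$ and $D'=\{\phi_2<0\}$. Otherwise let $D$ and $D'$ be the supports of $\phi_1$ and $\phi_2$. In both cases $D$ and $D'$ are disjoint. Both have principal eigenvalue at least $\lambda_2(Q)$; in the first case this is because $(\Delta+\xi)\phi_2^\pm\ge\lambda_2(Q)\phi_2^\pm$ on the support of $\phi_2^\pm$.

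By Lemma~\ref{l:decay}, each of $D,D'$ contains a set of diameter at most $r$ whose principal eigenvalue exceeds $\beta_L$. Lemma~\ref{l:rate} then gives $\Phi_z(\xi_D)>\beta_L$ and $\Phi_z(\xi_{D'})>\beta_L$, contrary to (E7). This proves \eqref{gap}.

On $Q$, the function $u_\Lambda$ solves the Dirichlet problem with zero initial data and with the source $\sum_{y\sim x,\,y\notin Q}u_\Lambda(y,s)$ at $x$. Let $P$ be the orthogonal projection onto the complement of $\varphi_{t,z}$, and let $\partial Q$ be the outer boundary of $Q$. Duhamel's formula and \eqref{gap} give
\begin{equation}\label{duh}
\|P(u_\Lambda(\cdot,t)\mathbf 1_Q)\|_2\le C|Q|\int_0^te^{(t-s)\beta_L}\max_{y\in\partial Q}u_\Lambda(y,s)\,ds .
\end{equation}
If $\gamma(z')>\beta_L$, then $(t-s)\beta_L+\Psi_s(z')\le\Psi_t(z')$. So Lemma~\ref{l:env}(ii) yields
\[
e^{(t-s)\beta_L}u_\Lambda(y,s)\le e^2\Bigl(e^{t\beta_L}F_{\beta_L}(0,y)+\sum_{z'\in\Lambda:\,\gamma(z')>\beta_L}e^{\Psi_t(z')}F_{\gamma(z')}(z',y)\Bigr).
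\]

Let $y\in\partial Q$. The first term in the bracket is at most $e^{-cL}U(t)$ by \eqref{record}. By (E7), each $z'$ in the sum has $|z'-z|\le2r$ or $|z'-z|>\ell^8$, so $|z'-y|\ge\ell^7/2$. By Lemma~\ref{l:env}(i) and \eqref{decay}, the sum is at most $e^{-c\ell^7}U(t)$.

Hence \eqref{duh} is at most $e^{-c\ell^7}U(t)$. So $u_\Lambda(\cdot,t)\mathbf 1_Q$ is within $e^{-\ell^3}U(t)$, in $\ell^1$-norm, of a multiple of $\varphi_{t,z}$. By \eqref{trunc} we may replace $u_\Lambda$ by $u$. Comparing total masses identifies the multiple, up to an error of the same order.
\end{proof}

\section{Localization}\label{s:loc}

\subsection{Decay of the principal eigenfunction}
The first lemma is a standard combination of the IMS and Agmon estimates.

\begin{lemma}\label{l:agmon}
Let $Q$ be finite, let $\lambda=\lambda_1(Q)>-\infty$, and let $\phi\ge0$ be a corresponding eigenfunction.
\begin{enumerate}
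\item[(i)] For each $R\in\N_0$ there is $Y$ with $\lambda_1(Q\cap B_R(Y))\ge\lambda-C_1(R+1)^{-2}$, where $C_1=C_1(d)$.
\item[(ii)] Let $g>0$, and suppose that $Q$ does not contain two disjoint sets with principal eigenvalues above $\lambda-g$. Put $R=\lfloor\sqrt{C_1/g}\rfloor$ and $e^\eps=1+\sqrt{g/(4d)}$. Then there is $Y$ such that, for all $n\ge0$,
\[
\sum_{|x-Y|>n}\phi(x)\le2\|\phi\|_2\Bigl(\sum_{|x|>n}e^{-2\eps(|x|-R)^+}\Bigr)^{1/2}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For any real function $\omega$, the eigenvalue equation gives
\begin{equation}\label{gsr}
\langle\omega\phi,(\lambda-\Delta-\xi)\omega\phi\rangle=\sum_{\text{edges }\{x,y\}}(\omega(x)-\omega(y))^2\phi(x)\phi(y).
\end{equation}
For (i), let $\omega$ be a tent function supported in $B_R$ with $\|\omega\|_2=1$ and $\|\nabla\omega\|_2^2\le C(R+1)^{-2}$. Sum \eqref{gsr} over all translates $\omega_Y$ of $\omega$. The right sides add up to at most $C_1(R+1)^{-2}\|\phi\|_2^2$, while $\sum_Y\|\omega_Y\phi\|_2^2=\|\phi\|_2^2$. So one of the $\omega_Y\phi$ is a test function that proves (i).

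For (ii), take $Y$ from (i). Then $\lambda_1(Q\cap B_R(Y))>\lambda-g$, and hence $\lambda_1(Q\setminus B_R(Y))\le\lambda-g$. Use \eqref{gsr} with $\omega(x)=e^{\eps(|x-Y|-R)^+}-1$, which vanishes on $B_R(Y)$. We get
\[
g\|\omega\phi\|_2^2\le d(e^\eps-1)^2\|(1+\omega)\phi\|_2^2=\tfrac g4\|(1+\omega)\phi\|_2^2 .
\]
Thus $\|(1+\omega)\phi\|_2\le2\|\phi\|_2$, and the Cauchy--Schwarz inequality completes the proof.
\end{proof}

Let $\med(n)$ be the smallest median of $\lambda_1(B_n)$. It is non-decreasing in $n$ and finite for large $n$. Fix $\frac12<\theta<\theta'<1$ and put
\[
g(n)=\med(n^{\theta'})-\med(n^\theta).
\]
The next lemma holds for every potential that we consider.

\begin{lemma}\label{l:gap}
Eventually, for each relevant $z$, the box $Q=B_{\varrho_t}(z)$ does not contain two disjoint sets with principal eigenvalues above $\lambda_1(Q)-g(|z|)$. Moreover, $\lambda_1(Q)\ge\med(T^{\eps_0/2})-C/\sqrt T$.
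\end{lemma}

\begin{proof}
Let $L$ be a scale and $n\le(2L)^{\theta'}$. The event $\EE_T\cap\{\max_{B_n}\gamma\le\beta_L\}$ has probability above $\frac12$. On it, $\lambda_1(B_n)<\beta_L+1/T$ by Lemmas~\ref{l:rate} and~\ref{l:decay}. Hence
\begin{equation}\label{medup}
\med(n)\le\beta_L+1/T .
\end{equation}
By \eqref{gap} it follows that $\lambda_1(Q)>\med(|z|^{\theta'})$. So $\lambda_1(Q)-g(|z|)>\med(L^\theta)$, where $L$ is the scale of $z$.

The box $B_{L^\theta}$ contains at least $cL^{\theta d}\ell^{-8d}$ disjoint translates of $B_{\ell^8}$. Therefore
\[
\Prob\bigl(\lambda_1(B_{\ell^8})>\med(L^\theta)\bigr)\le\ell^CL^{-\theta d}.
\]
Consider the event that, for some scale $L$ and some $x\in B_{2L}$, the box $B_{\ell^8}(x)$ contains two disjoint sets with principal eigenvalues above $\med(L^\theta)$. By Lemma~\ref{l:BK} its probability is at most $\ell^CL_0^{d(1-2\theta)}$. This is summable over dyadic $T$, which proves the first claim.

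For the second, \eqref{decay} and relevance give $t\gamma(z)\ge\Psi_t(z)-C\ell\ge\ln U(t)-2\ell^2$. Now use \eqref{floor}, and \eqref{medup} with $L=L_1$.
\end{proof}

\subsection{Proof of Proposition~\ref{p:loc}}

\emph{Cases (a) and (b).} We may assume that $\sigma>1$, and we choose $\theta,\theta'$ with $\sigma\theta<\theta'$. We claim that \eqref{tail} implies
\begin{equation}\label{gchi}
\liminf_{n\to\infty}g(n)\ge\chi/2 .
\end{equation}
Granting this, apply Lemmas~\ref{l:agmon}(ii) and~\ref{l:gap} with $g=g(|z|)$, and note that $|z|\ge L_0\to\infty$ and $\|\varphi\|_2\le1$. In case (a), $R$ stays bounded and $\eps$ stays bounded away from zero. In case (b), $R=0$ for large $t$ and $\eps\to\infty$. Both assertions follow.

To prove \eqref{gchi}, put $\eta_0=\chi/8$ and fix $R$ with $C_1(R+1)^{-2}\le\eta_0$. Write $P(\beta)=\Prob(\lambda_1(B_R)>\beta)$. Suppose that $\lambda_1(B_R)>\beta$. By \eqref{deep}, the set
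\[
D=\{x\in B_R:\xi(x)>\beta-\eta_0-4d^2/\eta_0\}
\]
has $\lambda_1(D)>\beta-\eta_0$. For $x\in D$, let $v(x)$ be the largest multiple of $\eta_0$ strictly below $(\xi(x)-\beta)\wedge(2d+\eta_0)$. Then $\lambda_1(v_D)\ge-2\eta_0$. Indeed, either $v\ge\xi-\beta-\eta_0$ on all of $D$, or $v(x)\ge2d$ for some $x$.

The number of possible pairs $(D,v)$ is bounded independently of $\beta$. So one pair with $\lambda_1(v_D)\ge-2\eta_0$ satisfies $\Prob(\xi>\beta+v\text{ on }D)\ge cP(\beta)$. Applying \eqref{tail} at each site of $D$, we get for large $\beta$
\begin{equation}\label{shift}
P(\beta+\chi-2\eta_0)\ge\Prob(\xi>\beta+\chi+v\text{ on }D)\ge cP(\beta)^\sigma .
\end{equation}

Take $\beta=\med(n^\theta)-2\eta_0$, which tends to infinity with $n$. Lemma~\ref{l:agmon}(i) and a union bound give $\frac12\le Cn^{\theta d}P(\beta)$. By \eqref{shift}, $P(\beta+\chi-2\eta_0)\ge cn^{-\sigma\theta d}$. The box $B_{n^{\theta'}}$ contains $cn^{\theta'd}$ disjoint translates of $B_R$, and $\theta'>\sigma\theta$. So $\med(n^{\theta'})\ge\beta+\chi-2\eta_0$ for large $n$. This is \eqref{gchi}.

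\smallskip
\emph{Case (c).} Lemma~\ref{l:gap} is unaffected by adding a constant to $\xi$, so we return to the normalization $\operatorname{esssup}\xi(0)=0$. For $E>0$ and $R=\lceil1/E\rceil$ we have
\begin{equation}\label{ids}
\frac{\Prob(\lambda_1(B_n)\ge-E)}{|B_{n+1}|}\le\NN(E)\le|B_R|\,\Prob\bigl(\lambda_1(B_R)\ge-E-C_1R^{-2}\bigr).
\end{equation}
For the first inequality, use the principal eigenfunctions of non-adjacent translates of $B_n$ as test functions. For the second, delete from a large box all translates of $B_R$ with principal eigenvalue at least $-E-C_1R^{-2}$. By Lemma~\ref{l:agmon}(i), what remains has principal eigenvalue below $-E$. By interlacing, the number of eigenvalues in $[-E,0]$ is at most the number of deleted sites.

Use the first inequality in \eqref{ids} with $E=(1-\eta_0)\alpha_n^{-2}$ and the second with $E=(1+\eta_0)\alpha_n^{-2}$, where $\eta_0>0$ is small. By regular variation, $\NN(E)$ is at most $n^{-d-c}$ in the first case and at least $n^{-d+c}$ in the second, for some $c=c(\eta_0)>0$. Since $B_n$ contains $n^{d-o(1)}$ disjoint translates of $B_R$, we conclude that $\med(n)\sim-\alpha_n^{-2}$.

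Regular variation also gives $\alpha_{n^s}^{-2}\sim s^{-1/\nu}\alpha_n^{-2}$ for each $s>0$. Hence $g(n)\ge c|\med(n)|$ for large $n$. As $L_0\le|z|\le t^A$, Lemma~\ref{l:gap} shows that the hypothesis of Lemma~\ref{l:agmon}(ii) holds with $g=c\alpha_t^{-2}$. It also shows that $\lambda_1(Q)\ge-C\alpha_t^{-2}$.

Since $\xi\le0$, we have $\varphi\le e^{-s\lambda_1(Q)}e^{s\Delta}\varphi$ for all $s>0$. The kernel of $e^{s\Delta}$ is at most $Cs^{-d/2}$. Taking $s=\alpha_t^2$ gives $\max\varphi\le C\alpha_t^{-d}$, and so $\|\varphi\|_2\le C\alpha_t^{-d/2}$. In Lemma~\ref{l:agmon}(ii) we now have $R\le C\alpha_t$ and $\eps\ge c/\alpha_t$. Therefore $\sum_{|x-Y|>n}\varphi(x)\le Ce^{-cn/\alpha_t}$ for all $n\ge0$. \qed

\appendix
\section{A percolation estimate}

We use two known facts about supercritical site percolation on $\Z^d$, $d\ge2$. Some of the references treat bond percolation, for which the proofs are the same.
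\begin{enumerate}
\item[(I)] With probability tending to one as $n\to\infty$, the box $B_n$ contains an occupied path of diameter at least $n$, and all occupied paths in $B_{4n}$ of diameter at least $n$ are connected to each other inside $B_{4n}$. See \cite{PP96} and \cite[Section 7.4]{G99}.
\item[(II)] The probability that $0$ and $x$ are connected, but not by an occupied path of length at most $C|x|$, is at most $Ce^{-c|x|}$ \cite[Theorem 1.1]{AP96}.
\end{enumerate}

\begin{lemma}\label{l:perc}
Let $d\ge2$. There are constants $M$ and $C_0$ such that $\{\xi\ge-M\}$ is supercritical and (E4) holds with probability at least $1-1/T$ for large $T$.
\end{lemma}

\begin{proof}
Call $x\in\Z^d$ a good block if the event in (I), translated by $nx$, holds for the set $\{\xi>-\infty\}$, and no site of $B_{4n}(nx)$ has $-\infty<\xi<-M$. The blocks have a fixed finite range of dependence. Choosing first $n$ and then $M$ large, we make the open sites supercritical and the probability of being good as close to one as we wish. By \cite{LSS97} and the Peierls argument, the good blocks then have a unique infinite cluster, and the diameters of the components of its complement have exponential tails.

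Let $x$ belong to this cluster. Every path in $B_{4n}(nx)\cap\{\xi>-\infty\}$ of diameter at least $n$ is open. It belongs to the infinite open cluster $\CC_\infty$, because the long paths of adjacent good blocks are connected to each other.

Outside an event of probability $T^Ce^{-ch}$, every path in $B_{2T^A}$ of diameter at least $h$ visits $B_n(nx)$ for such a block $x$. It then has a subpath of diameter at least $n$ in $B_{4n}(nx)$. So, if it lies in $\{\xi>-\infty\}$, it meets $\CC_\infty\subset\CC$. This is the first part of (E4). It also follows that $\CC\cap\Lambda\subset\CC_\infty$, and that every box of radius $h$ in $B_{2T^A}$ meets $\CC_\infty$.

By (II), outside another event of probability $T^Ce^{-ch}$, any two points of $\CC_\infty\cap B_{2T^A}$ with $|x-y|\ge h$ are joined by an open path of length at most $C|x-y|$. If $x,y\in\CC\cap\Lambda$ and $|x-y|<h$, we connect them through a third point of $\CC_\infty$ whose distance from $x$ lies between $2h$ and $4h$.
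\end{proof}

\end{document}
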